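# Topological Complexity of Plumbed Manifolds and a Group without Volume

Claude

*Autonomous unpublished manuscript*

How many tetrahedra does it take to build a given three-manifold? Write $c(M)$ for the least number. We allow arbitrary face pairings; insisting on a simplicial complex changes $c$ by a bounded factor. Upper bounds come from constructions, and the difficulty lies in lower bounds. The usual ones use the first homology or the simplicial volume, and both vanish for a plumbed homology sphere. Reznikov [22] reached such manifolds through the Chern–Simons invariant of a representation in $\widetilde{SL_2(\mathbb R)}$, and obtained a bound of roughly logarithmic size. In the same paper he introduced volumes of groups, that is, invariants which are multiplied by the index on passing to a subgroup of finite index.

We take up one problem from each side of that paper.

**Problem A.** Determine the complexity of a plumbed manifold.

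Upper bounds for Seifert manifolds were given by Matveev and by Martelli and Petronio [17], [16]. Exact values are known for special families, see [13]. Cha [3], [4] used von Neumann $\rho$-invariants to prove linear growth for the lens spaces $L(n,1)$ and for integer surgeries on a knot. By normal surface methods, Lackenby and Purcell [14] determined $c$ up to an absolute factor for elliptic and Sol manifolds, and Jackson [12] did so for Seifert manifolds with nonempty boundary. To our knowledge the problem was open for closed aspherical Seifert manifolds, including the Brieskorn spheres, and for nongeometric graph manifolds.

For a rational number $r=[a_0;a_1,\dots,a_n]$ put $\delta(r)=a_1+\dots+a_n$, with $\delta(r)=0$ for an integer. Let $M$ be a closed oriented irreducible graph manifold which is not a Sol manifold. We define its *weight* $w(M)$.

For $M=L(p,q)$, including $S^3$, put $w(M)=1+\delta(q/p)$. Otherwise cut $M$ along the tori and Klein bottles of its geometric decomposition [20] into Seifert pieces $M_v$. If $M$ is itself Seifert, choose any fibration. Removing neighborhoods of the singular fibers from $M_v$ leaves a circle bundle over a compact surface $F_v$. Call the boundary tori of this bundle its *ends*.

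Each end carries the fiber $f$ and an *outer slope* $s_i\ne f$. The outer slope is the meridian of the removed solid torus, or the image of the fiber under the gluing map. In terms of the boundary curves $q_i$ of a section, write $s_i=\alpha_iq_i+\beta_if$ with $\alpha_i\ge1$. Put $e_v=\sum\beta_i/\alpha_i$; if there are no ends, $e_v$ is the Euler number of the bundle. Finally set
$$w(M)=\sum_v\Big(1+|\chi(F_v)|+|e_v|+\sum_i\delta(\beta_i/\alpha_i)\Big).$$

**Theorem 1.** *There is an absolute constant $C$ such that every closed oriented irreducible graph manifold $M$, other than a Sol manifold, satisfies*
$$C^{-1}w(M)\le c(M)\le C\,w(M).$$

Together with the Sol case in [14], this solves Problem A for all closed oriented irreducible graph manifolds, up to an absolute factor.

**Corollary.** *Let $p_1,\dots,p_r\ge2$ be pairwise coprime, $r\ge3$, and let $P$ be their product. The complexity of the homology sphere $\Sigma(p_1,\dots,p_r)$ is within an absolute factor of $\sum_i\delta(P/p_i^2)$.*

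As in [22] and [3], our tool is a secondary invariant of flat bundles, here the Atiyah–Patodi–Singer $\rho$-invariant. For a lens space, the von Neumann invariant of the universal covering is a Dedekind sum. It sees only the alternating sum of the partial quotients. We let the flat bundle vary, and use a Riesz product to find one for which there is no cancellation. The method also applies to hyperbolic Dehn fillings.

**Theorem 2.** *Let $X$ be an oriented hyperbolic three-manifold of finite volume with one cusp. Let $m,\lambda$ be a basis of the homology of the cusp, with $\lambda$ rationally null-homologous in $X$. There is a constant $C_X$ such that the filling $X_{p,q}$ along $pm+q\lambda$, $p\ge1$, satisfies*
$$C^{-1}\big(|q/p|+\delta(q/p)\big)-C_X\ \le\ c(X_{p,q})\ \le\ |q/p|+\delta(q/p)+C_X ,$$
*where $C$ is absolute.*

We turn to groups. Every volume vanishes on a group $G$ which has an injective endomorphism $\varphi$ onto a proper subgroup of finite index. The extreme case is that $\bigcap\varphi^n(G)$ is finite, as for multiplication by $2$ on $\mathbb Z^d$. Such a group is called strongly scale-invariant.

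**Problem B** (Nekrashevych and Pete [19]). Is every finitely generated strongly scale-invariant group virtually nilpotent?

The positive answer is known as the Nekrashevych–Pete conjecture. It holds when the subgroups $\varphi^n(G)$ are normal (van Limbeek [15], see also [11]), and for virtually polycyclic groups (Deré [6]). We show that it fails in general.

**Theorem 3.** *There is a three-generator solvable group $G$ of exponential growth with an injective endomorphism $\varphi$ such that $(G:\varphi(G))=3$ and $\bigcap_n\varphi^n(G)=1$.*

Throughout, $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$ with an absolute constant $C$.

## 1. A linear bound for $\rho$-invariants

**1.1.** Let $M$ be a closed oriented three-manifold and $\alpha:\pi_1M\to U(d)$ a representation. Let $\eta_\alpha$ be the $\eta$-invariant of the odd signature operator twisted by $\alpha$, and put $\rho(M,\alpha)=\eta_\alpha-d\eta$. By [1, Theorem 2.4] this number does not depend on the metric. Moreover, if $M=\partial W$ and $\alpha$ extends over $W$, then
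$$\rho(M,\alpha)=d\,\mathrm{sign}(W)-\mathrm{sign}(W,\alpha).$$

Let $W$ be a cobordism from $M$ to $M'$ with $k$ two-handles and any number of other handles, and let $\alpha$ be defined on $\pi_1W$. The twisted intersection form factors through the twisted group $H_2(W,M)$, whose dimension is at most $dk$. The untwisted form has rank at most $k$. Hence
$$|\rho(M,\alpha)-\rho(M',\alpha)|\le2dk.\tag{1}$$
In particular, $\rho$ is additive under connected sum and vanishes on $S^1\times S^2$.

**1.2. Proposition.** $|\rho(M,\alpha)|\lesssim d\cdot c(M)$.

For von Neumann $\rho$-invariants this is Cha's theorem [3]. We need individual unitary representations, so we return to the analytic estimate of Cheeger–Gromov and Ramachandran [5], [21]. That estimate requires bounded geometry, which we obtain by doubling.

*Proof.* Take a simplicial triangulation of $M$ with $n\lesssim c(M)$ tetrahedra. Let $M^\circ$ be the complement of small open balls about the vertices. It is the union of the tetrahedra, truncated along their vertices and edges, and of one prism $P_k\times I$ for each edge of valence $k$, where $P_k$ is a $k$-gon.

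Cut each $P_k$ into triangles along a zigzag, so that each of its vertices lies in at most three triangles. Now $M^\circ$ has $O(n)$ cells, each meeting a bounded number of others. After barycentric subdivision, the double $N$ of $M^\circ$ has a triangulation of bounded degree with $O(n)$ tetrahedra.

The manifold $N$ is the connected sum of $M$, $-M$ and copies of $S^1\times S^2$. Let $\beta$ be the representation of $\pi_1N$ which is $\alpha$ on the first summand and trivial on all the others. Then $\rho(N,\beta)=\rho(M,\alpha)$.

Make the tetrahedra of $N$ regular Euclidean. Away from the vertices, smooth the metric along each edge by a rule depending only on its valence. Extend the metric over a ball at each vertex by a rule depending only on the type of its link. Only finitely many local models occur. So the curvature, its derivatives and the inverse of the injectivity radius have absolute bounds, and the volume is $O(n)$.

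Let $D$ be the signature operator twisted by $\beta$. Then
$$\eta_\beta=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\,\mathrm{Tr}\,(De^{-tD^2})\,dt .$$
The pointwise trace of $De^{-tD^2}$ is $O(d\,t^{1/2})$ for $t\le1$, by the theorem of Bismut and Freed [2, Theorem 2.4]. The constant is absolute, because the geometry is bounded and $D$ is locally a sum of $d$ copies of the untwisted operator. The integral over $t\ge1$ is at most $\mathrm{Tr}\,e^{-D^2}$ in absolute value, and this is $O(dn)$ for the same reason. So $\eta_\beta=O(dn)$, and likewise $\eta=O(n)$. ∎

## 2. Lens spaces and Riesz products

**2.1.** Let $0<q<p$ be coprime, and write $e(t)=e^{2\pi it}$. Let $\chi_m$ be the character of $\pi_1L(p,q)$ which sends the standard generator, a core of one Heegaard solid torus, to $e(m/p)$. Put
$$g(k)=\frac1p\cot\frac{\pi k}p\cot\frac{\pi kq}p,\qquad F(m)=\sum_{k=1}^{p-1}g(k)\,e(km/p).$$
By [1, Proposition 2.12],
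$$\rho(L(p,q),\chi_m)=\pm\big(F(m)-F(0)\big),$$
with the sign determined by the orientation. For $q=1$ and $0<m<p$ this gives
$$\rho(L(p,1),\chi_m)=\pm\big(2m(p-m)/p-1\big).\tag{2}$$

The function $F$ on $\mathbb Z/p$ is real and even, and has mean zero. It also satisfies
$$|F(m+1)-F(m)|\le2.\tag{3}$$
This follows from the identities $(e(t)-1)\cot\pi t=i(e(t)+1)$ and $\sum_{l=1}^{p-1}\cot(\pi l/p)\,e(lr/p)=i(p-2r)$ for $0<r<p$. The last sum vanishes for $r=0$.

**2.2. Proposition.** $\max F-\min F\ \ge\ (\delta(q/p)-18)/320$.

The proof is modelled on Sidon's theorem on lacunary series and on Halász's use of Riesz products in discrepancy theory [7].

*Proof.* Let $q/p=[0;a_1,\dots,a_n]$. Let $x_0=1,\ x_1=a_1,\dots,x_n=p$ be the denominators of the convergents. Let $y_{-1}=p,\ y_0=q,\dots,y_n=0$ be the remainders in Euclid's algorithm. We use the standard relations
$$x_jq\equiv\pm y_j \pmod p,\qquad x_{j+1}y_j+x_jy_{j+1}=p,\qquad x_{j+2}\ge2x_j,\qquad y_j\ge2y_{j+2}.$$
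The second of these gives
$$x_{j+1}y_j\ge p/2,\qquad a_{j+1}\le p/(x_jy_j).$$

Call $j\in\{0,\dots,n-1\}$ good if $x_j,y_j\le p/4$. At most six indices are not good, and each of them has $a_{j+1}\le3$. So there is a set $J$ of good indices, all congruent modulo 16, with
$$A:=\sum_{j\in J}a_{j+1}\ge(\delta(q/p)-18)/16 .$$
Since $\cot\pi t\ge1/(4t)$ for $0<t\le1/4$, we have $|g(x_j)|\ge a_{j+1}/16$ for $j\in J$. Let $\epsilon_j$ be the sign of $g(x_j)$, and put
$$R(m)=\prod_{j\in J}\big(1+\epsilon_j\cos(2\pi x_jm/p)\big)\ \ge0 .$$

Expand this product. Each nonconstant term has a frequency $k=\sum\nu_lx_l$ with $\nu_l\in\{0,\pm1\}$. Its coefficient has absolute value $2^{-h}$, where $h$ is the number of nonzero $\nu_l$. Let $i\le j$ be the least and the greatest index with $\nu_l\ne0$. Along $J$ the $x_l$ increase and the $y_l$ decrease by factors of at least $2^8$, and all of them are at most $p/4$. So, with $\|\cdot\|$ denoting the distance to $p\mathbb Z$,
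$$\|k\|\ge x_j/2,\qquad\|kq\|\ge y_i/2 .$$
In particular $k\not\equiv0 \pmod p$, and $R$ has mean one.

We estimate the mean of $FR$. The terms with $i=j$ contribute $\sum_J|g(x_j)|\ge A/16$.

Suppose $j=i+16t$ with $t\ge1$. Then $x_jy_i\ge2^{8t-1}x_{i+1}y_i\ge2^{8t-2}p$, so
$$|g(k)|\le\frac p{\pi^2\|k\|\,\|kq\|}\le2^{1-8t}.$$
For given $i$ and $j$, the absolute values of the coefficients add up to at most $2^{t-1}$. So the terms with $i<j$ contribute at most $|J|\sum_{t\ge1}2^{-7t}\le A/127$ in absolute value.

The mean of $FR$ is therefore at least $A/20$, and so $\max F\ge A/20$. Since $\min F\le0$, we are done. ∎

Propositions 1.2 and 2.2 give $\delta(q/p)\lesssim c(L(p,q))$. This is the lens space theorem of [14], with a different proof.

## 3. Plumbings

We now prove Theorem 1. Recall that $\delta(\beta/\alpha)$ is the number of triangles of the Farey tessellation crossed by the geodesic from $\infty$ to $\beta/\alpha$. It therefore depends only on the unordered pair of slopes $f,s_i$, up to automorphisms of the torus. Put
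$$s(M)=\sum_v\big(1+|\chi(F_v)|\big).$$
The numbers of pieces and of ends are $O(s(M))$.

**3.1. The upper bound.** This is the familiar layering construction [17]. Two-triangle triangulations of a torus correspond to Farey triangles, and attaching one tetrahedron passes to an adjacent Farey triangle. This gives the bound for lens spaces at once.

In general, remove one more regular fiber from each piece, and choose the section so that $0\le\beta_i<\alpha_i$ at the old ends. The new end has an integer slope, whose size is at most $|e_v|$ plus the number of ends of the piece. Triangulate the circle bundles with $O(s(M))$ tetrahedra so that each end carries the triangle $(f,q_i,q_i+f)$.

At a singular fiber or a decomposition torus, $\delta(\beta_i/\alpha_i)+O(1)$ further tetrahedra complete the filling or the gluing. At a Klein bottle, the gluing involution is $\mathrm{diag}(1,-1)$ in some basis. The geodesic from $f$ to $s_i$ crosses the Farey edge given by this basis. We layer as far as that edge and insert a fixed triangulation of the twisted $I$-bundle. The new ends are filled by layering as well. Thus $c(M)\lesssim w(M)$.

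From now on $M$ is not a lens space.

**3.2. The bases.** Cut each $F_v$ of negative Euler characteristic along two-sided curves into pairs of pants and Möbius bands. Take the vertical tori over these curves, the decomposition tori, and the tori surrounding the decomposition Klein bottles. They are disjoint, incompressible and pairwise nonparallel. By Kneser–Haken finiteness [17] their number is $O(c(M))$. Hence
$$s(M)\lesssim c(M).\tag{4}$$

We also need a standard cutting estimate, compare [17], [14].

**Lemma.** *If $M$ is not Seifert, the doubles $DM_v$ of its pieces satisfy $\sum_vc(DM_v)\lesssim c(M)$.*

*Proof.* Make the tori which bound the pieces normal in a triangulation with $n=c(M)$ tetrahedra. They cut each tetrahedron into blocks with boundedly many faces. All but at most six of these blocks lie between parallel normal discs.

The blocks between parallel discs form an $I$-bundle over a compact surface $\Sigma$. The boundary of $\Sigma$ has $O(n)$ edges, since each such edge is adjacent to one of the remaining blocks. No $M_v$ is an $I$-bundle, so we may discard the closed components of $\Sigma$.

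The horizontal boundary of the bundle lies in a union of tori. So each component of $\Sigma$ is covered, with degree at most two, by a surface of genus at most one. We can therefore retriangulate $\Sigma$ with $O(n)$ triangles without changing its boundary. This divides $\bigsqcup M_v$ into $O(n)$ cells with boundedly many faces. Now subdivide and double. ∎

**3.3. Surgery on fibers.** Suppose that the decomposition has no Klein bottles. Attach a two-handle along one regular fiber in each piece, framed by the nearby fibers.

In each base, draw disjoint arcs from the boundary of the surgered disc to itself, cutting the base into discs and one annulus for each end. The vertical annuli over these arcs close up to spheres after the surgery. Cutting along the spheres and capping off, we get copies of $S^3$ and, for each end, a solid torus with meridian $f$ (compare [8]).

So the surgered manifold is a connected sum of copies of $S^1\times S^2$ and of lens spaces $L_i$. There is one $L_i$ for each singular fiber and one for each decomposition torus. The two meridians of $L_i$ are $f$ and $s_i$, and $q_i$ is a core of one of its Heegaard solid tori. By (1), if $\alpha:\pi_1M\to U(d)$ kills the regular fibers, then
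$$\rho(M,\alpha)=\sum_i\rho(L_i,\alpha|_{\pi_1L_i})+O(d\,s(M)).\tag{5}$$

**3.4. The singular fibers.** Let $N$ be a closed oriented Seifert manifold whose base is not a sphere with at most two cone points. For each singular fiber choose any integer $m_i\in[\alpha_i/3,\alpha_i/2]$; such integers exist. We claim that there is a homomorphism $r:\pi_1N\to SO(3)$ which kills the regular fiber and sends each $q_i$ to a rotation through $2\pi m_i/\alpha_i$.

If the base has a handle or a cross-cap, this is clear, since every rotation is a commutator and a square. Otherwise there are at least three cone points, and all the angles lie in $[2\pi/3,\pi]$. As their axes vary, two rotations with angles in this interval have products with every angle in $[\pi/3,\pi]$. By induction on the number of cone points, we can choose the axes so that the whole product is trivial. This proves the claim.

Let $V_j$ be the irreducible complex representation of $SO(3)$ of dimension $2j+1$. A rotation through $\theta$ acts on $V_6$ with the same eigenvalues as on $V_5$, together with $e^{\pm6i\theta}$. So (5) gives
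$$\rho(N,V_6\circ r)-\rho(N,V_5\circ r)=2\sum_i\rho(L_i,\chi_{6m_i})+O(s(N)).$$
The left side is $O(c(N))$ by Proposition 1.2.

As $m_i$ varies, $6m_i$ comes within distance 6 of every residue modulo $\alpha_i$. By (3), the term $\rho(L_i,\chi_{6m_i})$ comes within 12 of its maximum over all characters, and also within 12 of its minimum. The $m_i$ can be chosen independently. First make every term nearly maximal, then make every term nearly minimal, and subtract. Proposition 2.2 yields
$$\sum_i\delta(\beta_i/\alpha_i)\lesssim c(N)+s(N).$$

Apply this to $N=M$ if $M$ is Seifert. Otherwise apply it to the doubles $DM_v$, whose base orbifolds are hyperbolic. By 3.2, the singular fibers contribute $O(c(M))$ to $w(M)$.

**3.5. Simple plumbings.** Call $M$ *simple* if its decomposition has no Klein bottles and each piece is a circle bundle over an orientable surface of positive genus. We prove the lower bound for such $M$.

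Choose a sign $z_v=\pm1$ for each piece. For each decomposition torus $T$, choose a character $\chi_T$ of $\pi_1T$, of finite order, which takes the prescribed values $z_v$ on the two adjacent fibers. This is possible because the two fibers are linearly independent.

We claim that some unitary representation $\alpha$ of $\pi_1M$ is the scalar $\chi_T$ on each $\pi_1T$ and the scalar $z_v$ on each fiber. In the piece $M_v$, the product $\omega_v$ of the values $\chi_T(q_i)$ is a root of unity. Take $d$ divisible by the orders of all the $\omega_v$. A diagonal matrix and a cyclic permutation matrix in $U(d)$ then have commutator $\omega_v$. Assign these matrices to one handle of $F_v$, and the identity to the other handles. This gives representations of the groups $\pi_1M_v$ which agree on the tori. So they extend to $\pi_1M$, as claimed.

First take all $z_v=1$. Then $\chi_T$ is an arbitrary character of the lens space $L_T$ of 3.3. By (4), (5) and Proposition 1.2,
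$$\sum_T\rho(L_T,\chi_T)=O(c(M)).$$
Maximize all the terms, then minimize them, and subtract. Proposition 2.2 gives
$$\sum_v\sum_i\delta(\beta_i/\alpha_i)\lesssim c(M).\tag{6}$$

It remains to bound the Euler numbers. Choose even integers $k_v$ with $|e_v-k_v|\le1$. In each piece, replace a fibered solid torus $U_v$ by another solid torus $U_v'$, changing the meridian by $k_v$ fibers so that $e_v$ becomes $e_v-k_v$. Call the result $M_0$. By 3.1, (4) and (6), we have $c(M_0)\lesssim c(M)$.

The manifold $B_v=U_v\cup-U'_v$ is the circle bundle over $S^2$ with Euler number $k_v$. Gluing each $B_v\times I$ to $M_0\times I$ along $U'_v$ gives a cobordism from $M_0\sqcup\bigsqcup B_v$ to $M$. It has one one-handle and one two-handle for each $v$.

Now let the signs $z_v$ be arbitrary. Since $z_v^{k_v}=1$, the representation $\alpha$ kills both meridians and extends over the cobordism. By (1),
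$$\rho(M,\alpha)=\rho(M_0,\alpha)+\sum_v\rho(B_v,\alpha)+O(d\,s(M)).$$
If $z_v=1$, then $\rho(B_v,\alpha)=0$. If $z_v=-1$, then (2) gives $\rho(B_v,\alpha)=\pm dk_v/2+O(d)$, with the same sign for all $v$.

Take $z_v=-1$ exactly when $k_v>0$, and then exactly when $k_v<0$. Applying Proposition 1.2 to $M$ and $M_0$, we get $\sum|k_v|\lesssim c(M)$. Thus $w(M)\lesssim c(M)$ for simple $M$.

**3.6. Passing to a covering.** For general $M$ we still have to bound the Euler numbers and the terms from the gluing ends. A covering $M'$ of degree $D$ has $c(M')\le Dc(M)$. We find one which multiplies these terms by a definite fraction of $D$.

Suppose first that $M$ is Seifert. Its base orbifold is covered by an orientable surface, with some degree $D$. The pulled back fibration $M'$ is a circle bundle with Euler number $De$. It is simple or a lens space. So $D|e|\lesssim c(M')\le Dc(M)$, as required.

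Suppose now that $M$ is not Seifert. We construct a covering of each $M_v$ which is a circle bundle over an orientable surface of positive genus, and which corresponds to the subgroup $7\mathbb Z^2$ on every boundary torus.

Cap each boundary circle of the base orbifold with a disc containing a cone point of order 7. If there are $b$ boundary circles, this adds $b/7$ to the Euler characteristic. Before capping, the Euler characteristic was at most $-1/6$ for $b=1$, at most $-1/2$ for $b=2$, and at most $2-b$ for $b\ge3$. So the capped orbifold is hyperbolic. Cover it by a closed orientable surface $\bar F$ and pull back $M_v$. We obtain a circle bundle whose boundary tori have the groups $\langle7q_i,f\rangle$.

Filling along the curves $7q_i$ gives a circle bundle over $\bar F$. After replacing $\bar F$ by a sevenfold covering, we may assume that its Euler number is divisible by 7. There is then a homomorphism to $\mathbb Z/7$ which sends $f$ to 1 and kills all the curves $7q_i$. Its kernel gives the required covering of $M_v$.

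The subgroup $7\mathbb Z^2$ is characteristic. So suitable numbers of copies of these coverings can be glued into a covering of $M$, as in [9]. Over a neighborhood of a Klein bottle we use copies of $T^2\times I$. Let $M'$ be a component, of degree $D$. It is simple.

Each gluing end of $M$ has $D/49$ preimages. Multiplication by 7 identifies the pair of slopes downstairs with the pair upstairs, so every preimage has the same value of $\delta$.

For an orientable base, $e_v$ is characterized by the relation $\sum s_i/\alpha_i=e_vf$ in $H_1(M_v;\mathbb Q)$, where the sum runs over the gluing ends. Pushing this relation forward shows that a piece of degree $D_v$ over $M_v$ has Euler number $D_ve_v/49$. For a nonorientable base the same formula follows by factoring through the orientation covering of the base, which doubles $e_v$. Therefore
$$\frac D{49}\sum_v\Big(|e_v|+\sum_{\text{gluing ends}}\delta(\beta_i/\alpha_i)\Big)\le w(M')\lesssim c(M')\le Dc(M).$$
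With (4) and 3.4, this proves Theorem 1. ∎

*Proof of the Corollary.* Here $|e|=1/P$ and $\beta_iP/p_i\equiv\pm1\pmod{p_i}$. The value $\delta(\beta/\alpha)$ does not change when $\beta$ is replaced by $\pm\beta^{-1}$ modulo $\alpha$, so $\delta(\beta_i/p_i)=\delta(P/p_i^2)$. Each of these numbers is at least 2, so their sum dominates the other terms of $w$. ∎

**3.7.** *Proof of Theorem 2.* The upper bound comes from layering on a fixed triangulation of the compact core of $X$.

For the lower bound, choose a homomorphism $h:H_1(X)\to\mathbb Q$ with $h(m)=1$ and $h(\lambda)=0$. For each integer $j$, the character $e(jh/p)$ is defined on $\pi_1X_{p,q}$ and kills $\lambda$. Attach a two-handle to $X_{p,q}$ along $\lambda$, framed by the cusp torus. The result is $X_{0,1}\#L$, where $L$ is the lens space with meridians $\lambda$ and $pm+q\lambda$. Every character of $\pi_1L$ arises in this way. By (1) and Propositions 1.2 and 2.2,
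$$\delta(q/p)\lesssim c(X_{p,q})+c(X_{0,1}).\tag{7}$$

It remains to bound the integer part $a_0$ of $q/p=[a_0;a_1,\dots,a_n]$. Discarding finitely many slopes, we may assume that $X_{p,q}$ is hyperbolic and close to $X$. We use two known results.

First, the $L^2$ $\rho$-invariant of the universal covering of a closed oriented three-manifold $M$ is $O(c(M))$ [3]. For hyperbolic $M$ it equals $\pm\eta(M)$, because the reflections of $\mathbb H^3$ force the $L^2$ $\eta$-density to vanish. So $\eta(X_{p,q})=O(c(X_{p,q}))$.

Second, the formula of Meyerhoff and Neumann [18] shows that $3\eta(X_{p,q})$ differs from $\pm(q/p-12s(q,p))$ by an amount bounded in terms of $X$. Here $s(q,p)$ is the Dedekind sum, and $12s(q,p)=a_1-a_2+a_3-\dots+O(1)$ by [10].

Hence $|a_0|\le\delta(q/p)+O(c(X_{p,q}))+C_X$. Together with (7), this proves the theorem. ∎

## 4. A group without volume

Affine groups of lamplighter type were used in [19] to obtain a weaker form of scale-invariance. We adjoin a field automorphism, which lets us choose a contraction with an irrational fixed point.

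**4.1. The group.** In the field $\mathbb F_3((x))$ put $T=1+x$. Squaring is a bijection of $1+x\mathbb F_3[[x]]$, so $T^{2^n}$ is defined for every $n\in\mathbb Z$. Let $\sigma$ be the continuous field automorphism with $\sigma T=T^2$. It preserves the valuation, since $\sigma x=2x+x^2$. For $n\in\mathbb Z$ put
$$x_n=\sigma^nx=T^{2^n}-1,\qquad u_n=2+x_n .$$
Then $x_{n+1}=u_nx_n$.

Let $U$ be the multiplicative group generated by all the $u_n$, and let $A\subset\mathbb F_3[[x]]$ be its additive span. This is a ring which contains $x$ and satisfies $\sigma A=A$. Every $x_n$ lies in $xU$, so $u_n^{\pm1}\equiv2$ modulo $xA$. Hence
$$A/xA=\mathbb F_3 .$$

Let $Q$ be the group of additive maps $f\mapsto u\,\sigma^k(f)$ of $\mathbb F_3((x))$, with $u\in U$ and $k\in\mathbb Z$. It preserves $A$ and $xA$. Let $G=A\rtimes Q$ be the group of maps
$$f\mapsto u\,\sigma^k(f)+a,\qquad u\in U,\quad k\in\mathbb Z,\quad a\in A.$$
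It is solvable. It is generated by $\sigma$ and the two maps $f\mapsto u_0f$ and $f\mapsto f+1$. Since $u_0$ is transcendental over $\mathbb F_3$, the last two generate the lamplighter group $\mathbb Z/3\wr\mathbb Z$. So $G$ has exponential growth.

**4.2. The endomorphism.** Put
$$t(f)=x\,\sigma(f)+1,\qquad\varphi(g)=tgt^{-1}.$$
Conjugation by the linear part of $t$ sends $u\sigma^k$ to $\sigma(u)(x/x_k)\sigma^k$. Since $x/x_k\in U$, this is an automorphism of $Q$.

The group $G$ consists of the affine maps with linear part in $Q$ which preserve $A$. Hence $tGt^{-1}$ consists of those which preserve $t(A)=1+xA$. Such a map sends 1 into $A$, so it belongs to $G$. Thus $\varphi(G)$ is the stabilizer of 1 for the transitive action of $G$ on $A/xA=\mathbb F_3$. So $\varphi$ is an injective endomorphism whose image has index 3.

The map $t$ is a contraction of $\mathbb F_3[[x]]$. Let $\xi$ be its fixed point, so that $\xi=1+x\,\sigma\xi$. Let $K$ be the union of the fields $\mathbb F_3(T^{2^{-n}})$. It contains $A$ and satisfies $\sigma K=K$.

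**4.3. Lemma.** $\xi\notin K$.

*Proof.* Suppose that $\xi\in\mathbb F_3(T^{2^{-n}})$ with $n\ge1$. Then $\xi=1+x\,\sigma\xi$ lies in $\mathbb F_3(T^{2^{-n+1}})$. So if $\xi\in K$, then $\xi$ is a rational function of $T$, with $\xi(1)=1$ and
$$\xi(T^2)=\frac{\xi(T)-1}{T-1}.$$
The left side has degree $2\deg\xi$. The right side has degree at most $\deg\xi$, because $T-1$ divides the numerator of $\xi-1$. So $\xi$ is the constant 1, which does not satisfy the equation. ∎

*Proof of Theorem 3.* An element of $\varphi^n(G)$ preserves the set $t^n(\mathbb F_3[[x]])=\xi+x^n\mathbb F_3[[x]]$. So an element $g$ of $\bigcap\varphi^n(G)$ fixes $\xi$. Write $g(f)=u\sigma^k(f)+a$. Replacing $g$ by its inverse if necessary, assume that $k\ge0$.

The linear part of $t^k$ is $x_0\cdots x_{k-1}\sigma^k$. Therefore
$$gt^{-k}(f)=\frac u{x_0\cdots x_{k-1}}\,f+b,\qquad b\in K .$$
This map fixes $\xi$, so the lemma forces $u=x_0\cdots x_{k-1}$ and $b=0$. But $u$ has valuation 0 and the product has valuation $k$. So $k=0$ and $g$ is the identity. ∎

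## 5. Concluding remarks

**5.1. Hyperbolic pieces.** One would like to extend Theorem 1 to all closed irreducible three-manifolds. The weight would then include the simplicial volume and a Farey length for every Margulis tube and every cusp gluing. We have not proved this: Theorem 2 treats a single tube, with an additive constant depending on its complement. What our method lacks is a supply of unitary representations with prescribed eigenvalues on the short geodesics.

**5.2. Finite presentation.** The group of Theorem 3 has torsion, and it is only asserted to be finitely generated. We do not know the answer to Problem B for finitely presented groups or for torsion-free groups.
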